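\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\mathbf{z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\Trap}{\mathsf{Trap}}
\newcommand{\Many}{\mathsf{Many}}

\title[The two-dimensional Coulomb gap]{Non-saturation of the Efros--Shklovskii bound in the two-dimensional Coulomb glass}
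\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ground state of the Coulomb glass on an $L\times L$ box with Gaussian site energies. The theory of Efros and Shklovskii predicts a linear Coulomb gap, whose finite-size form is a one-particle density of states of order $1/L$ at the Fermi level. We prove that at every disorder strength this density is at most $L^{-1-c}$ for some $c>0$.

The cause is the polarization of dipoles, which was believed to be unimportant in two dimensions. At all energies polynomially small in $L$, we show that bare one-particle excitations are rarer, by a power of $L$, than excitations dressed by dipoles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Coulomb glass is the standard model of localized electrons with unscreened repulsion in a random potential. Its best known feature, the Coulomb gap, is a depletion of one-particle energies near the Fermi level. Following Pollak \cite{Pol} and Srinivasan \cite{Sri}, Efros and Shklovskii \cite{ES} argued that in dimension $d$ the density of states behaves as $|E|^{\delta}$ with $\delta\ge d-1$. Whether the true ground state saturates this bound has been debated ever since (see \cite{ESS,MW}).

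In the plane the accepted answer has been yes. Efros \cite{Efr} derived the universal law $2|E|/\pi$ and argued that many-electron effects, which should be decisive for $d=3$, do not matter for $d=2$. This conclusion is restated in \cite{ESS,BM}, and mean-field theory also predicts saturation \cite{MP}. Simulations mostly reach only locally stable states, and they disagree: \cite{BEGS} supports the linear law, while \cite{MRD} reports an exponent near $1.2$. We know of no published proof of a power bound for this model.

We settle the question in its finite-size form, and the answer is no. The density of states at the Fermi level of a box of side $L$ is smaller than $1/L$ by a power of $L$ (Theorem \ref{t:main}), because of many-electron effects (Theorem \ref{t:dress}). The proof uses no decay of correlations, which is not known for this ground state. It rests on the convexity of the set of environments in which a given configuration is optimal.

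\subsection{Introducing the Coulomb gap through stability criteria}
No rearrangement can lower the energy of a ground state. The physical theory extracts two consequences from this.
\begin{itemize}
\item \textit{One-electron hops.} An occupied site and an empty site, both with energy within $\e$ of the Fermi level, are at distance at least $1/(2\e)$. This suggests that such sites have density $O(\e^d)$.
\item \textit{Polarization.} An added electron gains energy by flipping low-energy dipoles around it. The combined excitation is called an electronic polaron. For $d=3$ this should make bare excitations exponentially rare, while polarons still follow the law $\e^d$ \cite{Efr,BSE}. For $d=2$ the two densities were predicted to have the same order.
\end{itemize}
In a box the gap is cut off at the energy $1/L$. The scaling form $L^{-\delta}h(EL)$, used for instance in \cite{GP}, then gives a density of order $L^{-\delta}$ at the Fermi level. Saturation in the plane thus corresponds to the order $1/L$.

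\subsection{Summary of Results}
The following hold in two dimensions at every disorder strength.
\begin{itemize}
\item The one-particle density of states at the Fermi level is at most $L^{-1-c}$ (Theorem \ref{t:main}).
\item At energies below $L^{-\alpha}$, for any fixed $\alpha>0$, polarons outnumber bare excitations by a power of $L$ (Theorem \ref{t:dress}).
\item At the Fermi level, polarons obey the Efros--Shklovskii bound up to logarithms (Theorem \ref{t:pol}).
\end{itemize}

\subsection{The model and the main results}
Let $\Lambda=\{1,\dots,L\}^2$. Set $J(i,j)=1/|i-j|$ for $i\ne j$ and $J(i,i)=0$. Fix $W>0$ and let $(\phi_i)_{i\in\Lambda}$ be independent $N(0,W^2)$ variables. A configuration is an element $\sigma\in\{\pm\frac12\}^\Lambda$, where $\sigma_i=\frac12$ means that $i$ is occupied. Its energy is
\[
H(\sigma)=\sum_i\phi_i\sigma_i+\frac12\sum_{i,j}J(i,j)\sigma_i\sigma_j .
\]
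The ground state is the almost surely unique minimizer over all configurations, so the Fermi level is $0$. Given $\sigma$, set
\[
V_i=\sum_jJ(i,j)\sigma_j,\qquad E_i=\phi_i+V_i,\qquad s_i=-2\sigma_i,\qquad x_i=s_iE_i .
\]
Here $E_i$ is the one-particle energy and $s_i$ is the charge added by flipping $i$. For $D\subset\Lambda$ let $U_D(i)=\sum_{j\in D}s_jJ(i,j)$ and $I(D,D')=\sum_{i\in D'}s_iU_D(i)$. Flipping all sites of $D$ changes $H$ by $\Delta(D)=\sum_{i\in D}x_i+\frac12I(D,D)$. For disjoint sets,
\begin{equation}\label{e:add}
\Delta(D\cup D')=\Delta(D)+\Delta(D')+I(D,D').
\end{equation}

\begin{definition}[Dipoles and polarons]
A \emph{dipole} is a pair of nearest neighbours, exactly one of which is occupied. A \emph{polaron at $o$} is a disjoint union of $\{o\}$ and at most $\log L$ dipoles, all within distance $L^{1/4}$ of $o$.
\end{definition}

\begin{definition}[Densities of states]
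With $\sigma$ the ground state, let
\[
N_L(\e)=\frac1{L^2}\sum_{o\in\Lambda}\Pr(|E_o|\le\e),\qquad
\widetilde N_L(\e)=\frac1{L^2}\sum_{o\in\Lambda}\Pr\big(\Delta(D)\le\e\text{ for some polaron $D$ at }o\big).
\]
The densities at the Fermi level are $g_L=\limsup_{\e\downarrow0}N_L(\e)/2\e$ and $\widetilde g_L=\limsup_{\e\downarrow0}\widetilde N_L(\e)/2\e$.
\end{definition}

\begin{theorem}[Non-saturation]\label{t:main}
For every $W>0$ there is $c>0$ such that $g_L\le L^{-1-c}$ for all large $L$.
\end{theorem}

\begin{theorem}[Depletion by dipoles]\label{t:dress}
For every $W>0$ and $\alpha\in(0,1]$ there is $c>0$ such that, for all large $L$ and all $0<\e\le L^{-\alpha}$,
\[
N_L(\e)\le L^{-c}\,\widetilde N_L(2\e)+\e L^{-10}.
\]
\end{theorem}

\begin{theorem}[Efros--Shklovskii bound for polarons]\label{t:pol}
For every $W>0$ there is $C$ such that $\widetilde g_L\le CL^{-1}\log^5L$ for all large $L$.
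\end{theorem}

\begin{remark}
Take $\e=L^{-\alpha}$ with $\alpha<1$, far above the finite-size cutoff. By Theorem \ref{t:dress}, the linear law $N_L(\e)\asymp\e^2$ is incompatible with the bound $\widetilde N_L(2\e)=O(\e^2)$, although the physical theory asserts both. We prove the polaron bound only at the Fermi level. In particular, we do not determine the exponent in the limit where $L\to\infty$ is taken before $\e\to0$. Our constant $c$ is very small and does not explain the numerical value in \cite{MRD}.
\end{remark}

\subsection{Proof Ideas}
The heuristic is the planar version of the one in \cite{Efr,BSE}. A dipole at distance $\rho$ from an added charge is coupled to it with strength $\rho^{-2}$, and there are about $\rho^2$ such dipoles. If dipole energies have a positive density at zero, each of the $\log L$ scales offers a constant chance of polarization. A bare excitation must miss all these chances.

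The difficulty is to produce low-energy dipoles, conditionally on a rare event. Flipping a dipole could trigger a large rearrangement, since its potential $|y|^{-2}$ is not summable. We use three ideas.
\begin{enumerate}[label=(\roman*)]
\item The environments with a given ground state form a polyhedron whose faces are indexed by excitations. Integration by parts shows that, weighted by the areas of the faces, positive and negative charges nearly balance in every region.
\item Isolated charges of both signs cannot be abundant in one region, since they would combine into an excitation of negative energy. With (i), this shows that excitations carry little charge at large scales. The far field of a dipole is therefore harmless (Proposition \ref{p:stab}).
\item When we lower the energy of a dipole, one of its two sites might become unstable alone. We exclude this by comparison with nearby sites of small energy. A maximum principle shows that such sites are plentiful (Proposition \ref{p:trap}).
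\end{enumerate}

\subsection*{Outline}
Section \ref{s:tools} collects facts about polyhedra and random cuts. Theorem \ref{t:pol} is proved in Section \ref{s:pol}. Sections \ref{s:stab} and \ref{s:trap} carry out (ii) and (iii), and Section \ref{s:main} proves Theorems \ref{t:dress} and \ref{t:main}.

\section{Basic framework and tools}\label{s:tools}

\subsection*{Remark on Notations}
Unnumbered constants $c,C>0$ may vary between occurrences and, unless stated otherwise, depend only on $W$ and $\alpha$. We always take $L$ large after all constants have been fixed. We write $\B(y,\rho)$ for a disc in $\R^2$, and $a_\pm=\max(\pm a,0)$.

\subsection{Stability polyhedra}
Fix a configuration $\sigma$, a set $X\subset\Lambda$ and a real function $\Gamma$ on the subsets of $X$ with $\Gamma(\emptyset)=0$. Put $\hD=\Delta-\Gamma$ and
\[
K=\{\phi\in\R^X:\hD(D)\ge0\text{ for all }D\subset X\}.
\]
Since $\Delta(D)$ equals $\sum_{i\in D}s_i\phi_i$ plus a constant, $K$ is a convex polyhedron that is preserved by increasing any $s_i\phi_i$. Let $\gamma$ be the law of $(\phi_i)_{i\in X}$, let $\nu=\gamma(\cdot\,|K)$, and let $\bar\phi$ be the mean of $\nu$. The \emph{weight} of $D\neq\emptyset$ is
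\[
\pi_D=-\frac{\partial\log\gamma(K)}{\partial\Gamma(D)} .
\]
No two constraints are parallel, so $\gamma(K)$ is a $C^1$ function of $\Gamma$. The quantity $\pi_D\gamma(K)$ is $|D|^{-1/2}$ times the Gaussian surface area of the face $K\cap\{\hD(D)=0\}$. In particular this face is nonempty if $\pi_D>0$.

\begin{lemma}\label{l:poly}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item For $i\in X$ we have $p_i:=\sum_{D\ni i}\pi_D=s_i\bar\phi_i/W^2$.
\item For every $h\ge0$ we have $\sum_D\pi_Dh(D)\le-\log\nu\big(\hD(D)\ge h(D)\text{ for all }D\ne\emptyset\big)$.
\item If $v\in\R^X$ and $\|v\|_2\le1$, then
$\nu(\phi+v\notin K)\le\nu(|v\cdot\phi|>1)+C\sum_D\pi_D\big|\sum_{i\in D}s_iv_i\big|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding $t$ to $\Gamma(D)$ for all $D\ni i$ translates $K$ by $ts_i$ in coordinate $i$. Differentiating at $t=0$ gives (a). By Pr\'ekopa's theorem \cite{Pre}, marginals of log-concave functions are log-concave. Hence $\log\gamma(K)$ is concave in $\Gamma$ and lies below its tangent plane, which is (b).

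If $\phi\in K$ and $\phi+v\notin K$, then $\phi=\psi-tv$ with $t\in[0,1]$ and $\psi$ on the face of some $D$. The map $(\psi,t)\mapsto\phi$ has Jacobian $|D|^{-1/2}|\sum_{i\in D}s_iv_i|$. If $|v\cdot\phi|\le1$, the Gaussian density at $\phi$ is at most $e^{2/W^2}$ times that at $\psi$. This gives (c).
\end{proof}

\subsection{Random cuts}
Averaging a Coulomb energy over random partitions is a classical device \cite{CLY,GS}. We use two partitions for which the average is explicit. Let $\varphi_R$ be the centered Gaussian density on $\R^2$ with covariance $R^2\mathrm{Id}$.

\begin{lemma}\label{l:cut}
The following hold for all $D\subset\Lambda$.
\begin{enumerate}[label=(\alph*)]
\item Fix $o\in\R^2$ and $\rho>0$, and put $h_j=(\rho^2+|j-o|^2)^{-1/2}$. There is a random set $B\subset\R^2$, not depending on $D$, with
\[
-\Ex\, I(D\cap B,D\setminus B)=\frac\rho4\Big[\sum_{j\in D}h_j^2-\Big(\sum_{j\in D}s_jh_j\Big)^2\Big].
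\]
With probability at least $c$, the set $B$ is a disc and $\B(o,10\rho)\subset B\subset\B(o,20\rho)$.
\item Let $P$ run over the cells of the isotropic Poisson line tessellation in which two points at distance $t$ share a cell with probability $e^{-t/R}$. Then
\[
-\Ex\sum_PI(D\cap P,D\setminus P)\le\frac{|D|}R-cR\,\Big\|\sum_{i\in D}s_i\varphi_R(\cdot-i)\Big\|_2^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $o=0$. The stereographic map $\Theta(y)=(2\rho y,|y|^2-\rho^2)/(|y|^2+\rho^2)$ into the unit sphere satisfies $|\Theta(i)-\Theta(j)|=2\rho|i-j|h_ih_j$. Let $B=\{y:\Theta(y)\cdot\omega<t\}$, with $\omega$ uniform on the sphere and $t$ independent and uniform on $[-1,1]$. Then $B$ separates $i$ from $j$ with probability $\frac\rho2|i-j|h_ih_j$. Multiplying by $s_is_jJ(i,j)$ and summing over pairs gives the identity. The last assertion holds for an open set of $(\omega,t)$ that does not depend on $\rho$.

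(b) Let $\kappa(y)=\int_0^1e^{-t|y|}dt$. The left side equals $R^{-1}\big[|D|-\sum_{i,j\in D}s_is_j\kappa((i-j)/R)\big]$. Moreover $\hat\kappa(\xi)=\int_0^12\pi t(t^2+|\xi|^2)^{-3/2}dt\ge ce^{-|\xi|^2}$. Now apply Plancherel's identity.
\end{proof}

\section{Polarons at the Fermi level}\label{s:pol}

\begin{proof}[Proof of Theorem \ref{t:pol}]
Fix $\sigma$ and take $X=\Lambda$, $\Gamma=0$. Then $K$ is the event that $\sigma$ is the ground state. Put $\mathfrak m=1+\max_i\big(|\bar\phi_i|+|\sum_jJ(i,j)\bar\phi_j|\big)$. We claim that
\begin{equation}\label{e:polsum}
\sum_{D\text{ polaron}}\pi_D\le C\mathfrak mL\log^3L .
\end{equation}
This implies the theorem. Indeed, $\nu(\Delta(D)\le\e)/\e\to\pi_D$ as $\e\downarrow0$, and a set is a polaron at no more than $3\log L$ sites. Also $\sum_\sigma\gamma(K)\mathfrak m\le C\log L$, by Jensen's inequality and the bound $\sum_jJ(i,j)^2\le C\log L$.

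There are at most $e^{C\log^2L}$ polarons. To prove \eqref{e:polsum} we may therefore assume that some polaron $D_0$, at a site $o_0$, has $\pi_{D_0}\ge e^{-\log^3L}$.

\medskip\noindent\textbf{Step 1.} We bound the excitations attracted by $D_0$. Let $\mathsf A$ be the event that $\Delta(D)+I(D_0,D)\ge0$ for all $D$ disjoint from $D_0$. By \eqref{e:add}, it holds on the face of $D_0$. Fix $i\in D_0$. Starting from that face and increasing $s_i\phi_i$, we remain in $\mathsf A\cap K$. On the face $x_i\le|D_0|^2$, so $s_i\phi_i\le CL$. At such values the ratio of the Gaussian tail to the Gaussian density is at least $c/L$. Hence $\nu(\mathsf A)\ge c\pi_{D_0}/L$, and Lemma \ref{l:poly}(b) gives
\begin{equation}\label{e:neg}
\sum_{D\cap D_0=\emptyset}\pi_DI(D_0,D)_-\le2\log^3L .
\end{equation}

\noindent\textbf{Step 2.} We bound the excitations that meet $D_0$. If $\pi_D>0$, then \eqref{e:add}, evaluated on the face of $D$, shows that $I(G,D\setminus G)\le0$ for all $G\subset D$. Lemma \ref{l:cut}(a) with center $i$ and $\rho=1$ then gives $(\sum_{j\in D}s_jh_j)^2\le\sum_{j\in D}h_j^2$. Since $\sum_j|J(i,j)-h_j|\le C$, we obtain
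\[
|U_D(i)|\le C+\sum_{j\in D}\frac1{1+|j-i|^2}\qquad\text{for all }i\in\Lambda .
\]
We have $|I(D_0,D\setminus D_0)|\le\sum_{i\in D_0}(|U_D(i)|+|D_0|)$ and $p_j\le C\mathfrak m$. Therefore
\begin{equation}\label{e:meet}
\sum_{D\cap D_0\ne\emptyset}\pi_D|I(D_0,D\setminus D_0)|\le C\mathfrak m\log^3L .
\end{equation}

\noindent\textbf{Step 3.} By Lemma \ref{l:poly}(a),
\[
\sum_D\pi_DI(D_0,D\setminus D_0)=W^{-2}\sum_{j\notin D_0}U_{D_0}(j)\bar\phi_j\le C\mathfrak m\log^2L .
\]
With \eqref{e:neg} and \eqref{e:meet} this yields $\sum_{D\cap D_0=\emptyset}\pi_D|I(D_0,D)|\le C\mathfrak m\log^3L$. A polaron $D$ at a site $o$ with $|o-o_0|\ge10L^{1/4}$ is disjoint from $D_0$ and satisfies
\[
|I(D_0,D)|\ge\frac1{|o-o_0|}-\frac{C\log^2L}{|o-o_0|^2}\ge\frac1{2L}.
\]
All other polarons meet $\B(o_0,10L^{1/4})$, so their total weight is at most $C\mathfrak mL^{1/2}$. This proves \eqref{e:polsum}.
\end{proof}

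\section{Stability of the ground state under dipole fields}\label{s:stab}

\subsection{Setup and statement}
From now on we fix $\alpha\in(0,1]$, $0<\e\le L^{-\alpha}$, a configuration $\sigma$ and a site $o$, and we take $X=\Lambda\setminus\{o\}$. All estimates are uniform in $\e$, $\sigma$ and $o$. By reflection, we may assume that both coordinates of $o$ are at most $(L+1)/2$. Put
\[
\rho_k=10^k\lceil L^{\alpha/5}\rceil,\qquad Z_k=\big(o+[2\rho_k,3\rho_k)^2\big)\cap\Z^2,\qquad 1\le k\le m,
\]
where $m$ is the largest integer with $5\rho_m\le L^{\alpha/4}$. Then $c\log L\le m\le\log L$.

Fix a smooth function $\chi$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. For a constant $A\geq 1$ and a power of two $\ell_0$, define
\[
f(y)=\chi(|y|/\ell_0)\frac y{|y|^3},\qquad F_z(D)=\Big\|\sum_{j\in D}s_jf(j-z)\Big\|_\infty .
\]
Thus $F_z(D)$ measures the field at $z$ created by the distant part of $D$. A \emph{selection} is a set $\z\subset\bigcup_kZ_k$ with at most one point in each $Z_k$. Let $K_\z$ be the polyhedron associated with
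\[
\Gamma(D)=\big(-s_oU_D(o)-\e\big)_++A\sum_{z\in\z}F_z(D).
\]
Equivalently, $\phi\in K_\z$ if and only if
\begin{equation}\label{e:Kz}
\Delta(D)+\tau s_oU_D(o)\ge A\sum_{z\in\z}F_z(D)-\tau\e\qquad\text{for all }D\subset X,\ \tau\in\{0,1\}.
\end{equation}

Let $\cQ_n$ be the partition of $\R^2$ into dyadic squares of side $b=2^n$, which we call $b$-squares. Sums over sites are restricted to $X$. Let $\Xi(\phi)$ be the sum of the positive parts of all of the following quantities:
\begin{gather*}
|\phi_i|-\log L,\qquad\qquad\sum_{z\in Z_k}\Big\|\sum_j\phi_jf(j-z)\Big\|_\infty-\frac{C_0\rho_k^2}{\ell_0},\\
\sum_{\beta}\bigg[\Big|\sum_{i\in\beta}\phi_i\Big|+\Big(\sum_{i\in\beta}|\phi_i|-Wb^2\Big)_+\bigg]-\frac{C_0\rho^2}b .
\end{gather*}
Here $i\in X$, $k\le m$, $\rho\in[L^{\alpha/5},2L]$ is an integer, $1\le b\le L^{\alpha/20}$ is a power of two, and $\beta$ runs over the $b$-squares that meet $\B(o,20\rho)$. For $C_0=C_0(W)$ large, each sum has mean at most half of the term subtracted from it. The two sums have Lipschitz constants at most $C\rho_k\log L$ and $C\rho$. Gaussian concentration therefore gives
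\begin{equation}\label{e:Xi}
\Ex\,\Xi\le L^{-100}.
\end{equation}
We call $K_\z$ \emph{regular} if $\int\Xi\,d\nu\le1$, where $\nu=\gamma(\cdot\,|K_\z)$.

\begin{proposition}\label{p:stab}
Fix $A\geq1$ and $\zeta>0$, and then take $\ell_0$ large enough. If $K_\z$ is regular and $\z\cap Z_k=\emptyset$, then
\[
\frac1{|Z_k|}\sum_{z\in Z_k}\gamma(K_{\z\cup\{z\}})\ge(1-\zeta)\gamma(K_\z).
\]
\end{proposition}

The main input is that excitations are nearly neutral at large scales. The bound is weak, but it is summable over scales.

\begin{lemma}\label{l:neutral}
Let $K_\z$ be regular and let $\rho\in[L^{\alpha/5},2L]$ be an integer. There is a disc $B\supset\B(o,10\rho)$ with $\sum_{i\in B}p_i\le C\rho^2$ such that the charges $q_Q(D)=\sum_{i\in D\cap B\cap Q}s_i$ satisfy
\[
a_n:=\frac1{\rho^2}\sum_D\pi_D\sum_{Q\in\cQ_n}|q_Q(D)|\le Cn^{-5/4},\qquad1\le n\le\log_2(2L).
\]
The constant $C$ does not depend on $A$ or $\ell_0$.
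\end{lemma}

We first deduce the proposition.

\begin{proof}[Proof of Proposition \ref{p:stab}]
Write $f=\sum_\ell f_\ell$ over powers of two $\ell\ge\ell_0$, where
\[
f_\ell(y)=\big[\chi(|y|/\ell)-\chi(|y|/2\ell)\big]\frac y{|y|^3}.
\]
Only $\ell\le2L$ contributes. For $\ell=2^n$, apply Lemma \ref{l:neutral} with $\rho=\max(\ell,\rho_k)$. For $z\in Z_k$, the function $f_\ell(\cdot-z)$ is supported in $B$. Moving each site to the center of its square in $\cQ_{\lceil n/2\rceil}$ gives
\[
\Big\|\sum_{j\in D}s_jf_\ell(j-z)\Big\|_\infty\le\frac C{\ell^2}\sum_{Q\in\cQ_{\lceil n/2\rceil},\ Q\subset\B(z,10\ell)}\Big(|q_Q(D)|+\ell^{-1/2}|D\cap B\cap Q|\Big).
\]
A given $Q$ appears for a fraction at most $C\ell^2/\rho^2$ of the points $z\in Z_k$. Hence
\[
\frac1{|Z_k|}\sum_{z\in Z_k}\sum_D\pi_DF_z(D)\le C\sum_{n\ge\log_2\ell_0}\big(n^{-5/4}+2^{-n/2}\big)\le C(\log\ell_0)^{-1/4}.
\]
Now $\phi\in K_{\z\cup\{z\}}$ exactly when $\phi+v\in K_\z$ for the four vectors $v$ given by the components of $\pm Af(\cdot-z)$. These have $\|v\|_2\le CA/\ell_0\le1$. By Lemma \ref{l:poly}(c), regularity and Markov's inequality, the average of $1-\nu(K_{\z\cup\{z\}})$ is at most $CA\big(\ell_0^{-1}+(\log\ell_0)^{-1/4}\big)$. This is below $\zeta$ for large $\ell_0$.
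\end{proof}

\subsection{Proof of Lemma \ref{l:neutral}}
Write $K=K_\z$, and consider only sets $D$ with $\pi_D>0$. Call a $b$-square $\beta$ \emph{heavy} if $\sum_{i\in\beta}p_i>2b^2/W$. By regularity, Jensen's inequality and Lemma \ref{l:poly}(a),
\begin{equation}\label{e:reg}
p_i\le C\log L,\qquad\sum_\beta\Big|\sum_{i\in\beta}s_ip_i\Big|+\sum_{\beta\text{ heavy}}\sum_{i\in\beta}p_i\le\frac{C\rho^2}b\qquad(b\le L^{\alpha/20}),
\end{equation}
where $\beta$ runs over the $b$-squares meeting $\B(o,20\rho)$. The case $b=1$ gives $\sum_{i\in\B(o,20\rho)}p_i\le C\rho^2$. The proof has six steps.

\medskip\noindent\textbf{Step 1: Cutting excitations.} Let $w_i=J(o,i)+A\sum_{z\in\z}|f(i-z)|$. For $G\subset D$ put
\[
e(G,D)=-I(G,D\setminus G)+\sum_{i\in G}w_i .
\]
Since $\Gamma\ge0$ and $\Gamma(D)\le\Gamma(D\setminus G)+\sum_{i\in G}w_i$, identity \eqref{e:add} gives
\begin{equation}\label{e:piece}
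0\le\Delta(G)\le\hD(D)+e(G,D)\qquad\text{on }K.
\end{equation}
Evaluating on the face of $D$ shows that $e(G,D)\ge0$. On that face, \eqref{e:add} also gives
\[
I(G,D\setminus G)\le\Gamma(D)-\Gamma(G)-\Gamma(D\setminus G)\le\e .
\]
Take $B$ from Lemma \ref{l:cut}(a), and sum the nonnegative quantities $\pi_D[\e-I(D\cap B,D\setminus B)]$ over all $D$ meeting $\B(o,20\rho)$. The sum has mean at most $C\e\rho^2+C\rho\log^2L$. Also $\sum_{i\in\B(o,20\rho)}p_iw_i\le C(\rho+A\log^2L)\log L$. We may therefore fix a disc $B$ between $\B(o,10\rho)$ and $\B(o,20\rho)$ such that, with $D^*=D\cap B$,
\[
\sum_D\pi_De(D^*,D)\le\rho^2L^{-\alpha/20}.
\]
For any partition, $\sum_Pe(D^*\cap P,D)=e(D^*,D)-\sum_PI(D^*\cap P,D^*\setminus P)$. So for $R\le L^{\alpha/20}$, Lemma \ref{l:cut}(b) yields
\begin{equation}\label{e:cut}
\sum_D\pi_D\bigg[\Ex\sum_Pe(D^*\cap P,D)+R\,\Big\|\sum_{i\in D^*}s_i\varphi_R(\cdot-i)\Big\|_2^2\bigg]\le\frac{C\rho^2}R .
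\end{equation}

\noindent\textbf{Step 2: Choice of scales.} The sequence $a_n$ is nonincreasing and $a_0\le C$. It therefore suffices to prove that, for all $N$ larger than a constant and with $2^{2N}\le L^{\alpha/20}$,
\begin{equation}\label{e:rec}
a_{2N}\le C\delta_N,\qquad\text{where }\delta_N:=a_NN^{-1/4}\log N+N^{-5/4}.
\end{equation}
Indeed, iteration gives $a_N\le CN^{-5/4}$ along a doubling sequence that reaches $c\log L$, and monotonicity covers the remaining indices.

Let $T\in[N^5,2N^5)$ be a power of two and let $\eta=N^{-0.7}$. Define $a'_n$ like $a_n$, with $|q_Q|^{0.99}$ in place of $|q_Q|$. This sequence is also nonincreasing, and $a_n'\le a_n$. By pigeonhole there are $n$ and $n'=n+30\log_2T$ in $[N,2N]$ with
\begin{equation}\label{e:flat}
(a_n-a_{n'})+(a'_n-a'_{n'})\le Ca_NN^{-1}\log N .
\end{equation}
Set
\[
b=2^n,\qquad r=T^{10}b,\qquad R=T^{20}b,\qquad S=T^{30}b,\qquad\delta=T^2/R .
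\]
Since $b\ge2^N$, it exceeds any fixed power of $T$. The letter $\beta$ now denotes a $b$-square, with center $y_\beta$. A \emph{record} is a pair $(D,Q)$, where $Q$ is an $S$-square and $\sum_{\beta\subset Q}|q_\beta(D)|>0$. It has weight $\pi_D$ and \emph{mass} $\pi_D\sum_{\beta\subset Q}|q_\beta(D)|$. The total mass is $\rho^2a_n$.

\medskip\noindent\textbf{Step 3: Discarding records.} We successively discard five families, each of mass at most $C\rho^2\delta_N$.

(i) Discard the \emph{crowded} records, those with $|D^*\cap Q|>T$. Their mass is at most $\rho^2(a_n-a_{n'})+\sum_{\text{crowded}}\pi_D|q_Q(D)|$. Let $R_1=ST^{-1/4}$ and $\psi_D=\sum_{i\in D^*}s_i\varphi_{R_1}(\cdot-i)$. For a given $D$, the crowded squares have total area at most $S^2|D^*|/T$. Writing $Q(i)$ for the $S$-square containing $i$, we get
\[
\sum_{Q\text{ crowded}}|q_Q(D)|\le S\Big(\frac{|D^*|}T\Big)^{1/2}\|\psi_D\|_2+2\sum_{i\in D^*}\int_{Q(i)^c}\varphi_{R_1}(y-i)\,dy .
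\]
Sum this against $\pi_D$. By Cauchy--Schwarz and \eqref{e:cut}, the first term contributes at most $C\rho^2T^{-1/4}$. Treating heavy squares by \eqref{e:reg}, the second contributes at most $C\rho^2(R_1/S+1/b)$.

(ii) Write $u=\sum_{\beta\subset Q}|q_\beta|\le T$, and discard the records with $\max_\beta|q_\beta|<u/(1+\eta)$. For these,
\[
\sum_{\beta\subset Q}|q_\beta|^{0.99}-|q_Q|^{0.99}\ge\big((1+\eta)^{0.01}-1\big)u^{0.99}\ge c\eta T^{-0.01}u,
\]
so \eqref{e:flat} bounds their mass. Every remaining record has a \emph{core}: a $b$-square of charge $q\ne0$ such that the other $b$-squares of $Q$ have $\sum|q_\beta|\le\eta|q|$. Let $y$ denote the center of the core.

(iii) Discard the records for which $D^*\cap Q$ meets a heavy $b$-square, and then those with $\B(y,TR)\not\subset Q$. By \eqref{e:reg}, their mass is at most $C\rho^2(T/b+TR/S)$. From now on every $\beta$ satisfies
\begin{equation}\label{e:vol}
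\sum_{(D,Q)\text{ remaining},\ Q\supset\beta}\pi_D|D^*\cap\beta|\le Cb^2 .
\end{equation}

(iv) A \emph{body} of a record is a set $G$ with $D^*\cap\B(y,T^3r)\subset G\subset D^*\cap Q$ and $e(G,D)\le\delta$. In the tessellation at scale $R$, the cell of $y$ lies between $\B(y,T^3r)$ and $\B(y,TR)$ with probability at least $\frac12$. A record without a body therefore has $\Ex\sum_{P\subset Q}e(D^*\cap P,D)\ge\delta/2$. By \eqref{e:cut}, such records have weight at most $C\rho^2/T^2$, and hence mass at most $C\rho^2/T$. Discard them, and fix a body for every other record.

(v) Discard the records whose body violates
\begin{equation}\label{e:soft}
\nu(\Delta(G)\le2\delta)\ge S^{-3T}.
\end{equation}
A square $Q$ has at most $S^{3T}/2$ sets of at most $T$ sites. So with $\nu$-probability at least $\frac12$, all bodies in $Q$ that violate \eqref{e:soft} have $\Delta(G)>2\delta$. By \eqref{e:piece}, the corresponding $D$ then have $\hD(D)\ge\delta$. Lemma \ref{l:poly}(b) bounds their total weight by $1/\delta$. The discarded mass is at most $C(\rho/S)^2T/\delta\le C\rho^2/b$.

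\medskip\noindent\textbf{Step 4: Shrinking a body.} Fix a remaining record. Call $\beta$ \emph{near} if $\beta\subset\B(y,T^3r)$. We claim that there is a square $\Sigma\subset\B(y,3r)$, centered at $y$ and made of $b$-squares, such that $G'=D^*\cap\Sigma$ satisfies
\begin{equation}\label{e:small}
\Delta(G')\le\hD(D)+\delta+C_1\eta q^2/r\qquad\text{on }K,
\end{equation}
with $C_1$ an absolute constant. By \eqref{e:add} and \eqref{e:piece}, it is enough to arrange that $-I(G',G\setminus G')\le C_1\eta q^2/r$.

Choose the half-side of $\Sigma$ uniformly among its admissible values in $[r,2r]$. Sites of $G$ outside the near squares contribute at most $C/(Tr)$ to $|I|$. With probability at least $\frac12$, no site of $G$ lies within $r/(10T)$ of $\partial\Sigma$. In that case, moving the other sites to the centers of their $b$-squares changes $I$ by at most $CT^4b/r^2\le C/(Tr)$. After this move, pairs involving the core contribute at most $\eta q^2/r$. Two other squares $\beta,\beta'$ are separated by $\partial\Sigma$ with probability at most $C|y_\beta-y_{\beta'}|/r$. Their total absolute contribution thus has mean at most $C\eta^2q^2/r$. Since $1/T\le\eta$, the claim follows.

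\medskip\noindent\textbf{Step 5: Opposite cores exclude each other.} Let $d$ be the largest power of two with $d\le r/(4C_1\eta)$. Then $d\le Tr$ and $r\le C\eta d$. For a $d$-square $\omega$, let $\mu^\pm_\omega$ be the sum of $\pi_D|q|$ over the remaining records whose core lies in $\omega$ and has sign $\pm$. We show that
\begin{equation}\label{e:excl}
\min(\mu_\omega^+,\mu_\omega^-)\le C\eta^2d^2 .
\end{equation}
Among these records choose one with the largest $|q|$. Denote its body, core center and core charge by $G_1$, $y_1$ and $q_1$. By symmetry assume $q_1>0$. Let
\[
\Phi(y')=\sum_{\beta}\frac{|q_\beta|}{|y'-y_\beta|},
\]
where the charges are those of the chosen record, and $\beta$ runs over its near squares other than the core. A term with $y_\beta=y'$ is omitted.

Consider a record counted by $\mu_\omega^-$, with core center $y$, core charge $q<0$, and $\Sigma,G'$ as in Step 4. Call it \emph{exceptional} in the following three cases.
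\begin{itemize}
\item $|y-y_1|\le6r$. By \eqref{e:vol}, these records contribute at most $Cr^2$ to $\mu^-_\omega$.
\item $G'$ comes within distance $\varrho=(T^3bd)^{1/2}$ of $G_1$. By \eqref{e:vol}, these contribute at most $CT^2\varrho^2\le Cr^2$.
\item $\sum_{\beta\subset\Sigma}|q_\beta(D)|\Phi(y_\beta)\ge|q|q_1/(10d)$. Since $\sum_\beta|q_\beta(D)|\le2|q|$, this implies
\[
|q|\le\frac{20d}{q_1}\sum_{\beta\subset\Sigma}|q_\beta(D)|\Big(\Phi(y_\beta)-\frac{q_1}{40d}\Big)_+ .
\]
The function $\Phi$ is dominated by a convex combination of translates of $\eta q_1/|\cdot|$. Convexity gives $b^2\sum_\beta(\Phi(y_\beta)-q_1/40d)_+\le C\eta^2q_1d$. By \eqref{e:vol}, these records contribute at most $C\eta^2d^2$.
\end{itemize}
For any other record, $G_1$ and $G'$ are disjoint, and we estimate $I(G_1,G')$. Sites of $G_1$ outside its near squares contribute at most $C/(Tr)$. Moving all other sites to the centers of their $b$-squares costs at most $CT^2b/\varrho^2$. Both errors are $o(1/d)$ as $N\to\infty$. Since $6r<|y-y_1|\le\sqrt2d$,
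\[
I(G_1,G')\le-\frac{(1-2\eta)|q|q_1}{|y-y_1|}+\frac{|q|q_1}{10d}+o(1/d)\le-\frac{|q|q_1}{2d}.
\]
As $|q|\le q_1$, the last term of \eqref{e:small} is at most $|q|q_1/(4d)$. On the event $K\cap\{\Delta(G_1)\le2\delta\}$, the inequality $\Delta(G_1\cup G')\ge0$ therefore forces
\[
\hD(D)\ge\frac1{4d}-3\delta\ge\frac1{5d}
\]
for all non-exceptional records at once. By \eqref{e:soft} and Lemma \ref{l:poly}(b), their total weight is at most $15dT\log S$. They contribute at most $15dT^2\log S\le r^2$ to $\mu^-_\omega$. This proves \eqref{e:excl}.

\medskip\noindent\textbf{Step 6: Charge balance.} By definition, $\sum_D\pi_Dq_\omega(D)=\sum_{i\in\omega\cap B}s_ip_i$. The left side differs from $\mu_\omega^+-\mu_\omega^-$ only through discarded records and charges outside cores. Apply \eqref{e:reg} at scale $d$, using $p_i\le C\log L$ on the squares that meet $\partial B$. We obtain
\[
\sum_\omega|\mu^+_\omega-\mu^-_\omega|\le\frac{C\rho^2}d+C\rho d\log L+C\rho^2\delta_N+\eta\rho^2a_n\le C\rho^2\delta_N .
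\]
Since $\eta^2\le N^{-5/4}$, \eqref{e:excl} now gives $\sum_\omega(\mu_\omega^++\mu_\omega^-)\le C\rho^2\delta_N$. The remaining records have mass at most twice this sum. Hence $a_{2N}\le a_n\le C\delta_N$, which is \eqref{e:rec}. \qed

\section{Soft sites and a local maximum principle}\label{s:trap}

We construct a pattern of site energies that forces two sites of opposite sign to have small energy, whatever happens elsewhere. Let $e_1=(1,0)$.

\begin{proposition}\label{p:trap}
There are constants $b_0,M\ge1$ and $\theta\in(0,1)$, depending only on $W$, and compact sets $\Trap(z)\subset\R^X$ for $z\in\bigcup_kZ_k$, not depending on $\sigma$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Let $\Many$ be the event that, for every $k$, $\Trap(z)$ holds for at least $\theta|Z_k|$ points $z\in Z_k$. Then $\gamma(\Many)\ge1-L^{-100}$.
\item Suppose that $\phi\in\Trap(z)$ and that $x_j\ge0$ for all $j\in X$. Then $|\phi_j|\le M\log(3+|j-z|)$ on $X$. The site $z$ is occupied, the sites $z\pm e_1$ are empty, and $|V_j|\le M$ at these three sites. Finally, there are two other sites $i^\pm\in z+[-b_0,b_0]^2$ with $s_{i^\pm}=\pm1$ and $x_{i^\pm}\le\frac1{10}$.
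\end{enumerate}
\end{proposition}

\begin{proof}
In Steps 1 to 3, the constants $c,C$ are absolute. In particular they do not depend on the integers $M_2$, $d_0$ and $b_0$, which are chosen large in this order.

\medskip\noindent\textbf{Step 1: The pattern.} Let $\mathcal H=z+\{-b_0+1,\dots,b_0\}^2$. Let $\sigma^0_j=\frac12(-1)^{\|j-z\|_1}$ on $\mathcal H$ and $\sigma^0_j=0$ elsewhere. Put $V^0_j=\sum_iJ(j,i)\sigma_i^0$. The potential of a $2\times2$ checkerboard block decays like the inverse cube of the distance, so $|V^0_j|\le C$.

List the multiples of $\frac1{100}$ in $[-M_2,M_2]$ as $v_1,\dots,v_{n_0}$. Call the sites $i_l=z+(0,ld_0)\in\mathcal H$, $1\le l\le n_0$, \emph{probes}. We take $d_0\ge100n_0$.

View $\Lambda$ as a subset of $\R^3$. As in \cite{Ons}, we smear each charge over a sphere of radius $\frac14$, whose potential is $\cG(Y)=1/\max(|Y|,\frac14)$. Put $c_j=\frac1{2(1+|j-z|)}$ for $j\in X\setminus\mathcal H$, and $c_j=0$ otherwise. Define the barrier
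\[
\Upsilon(Y)=\sum_jc_j\big[\cG(z-j)-\cG(Y-j)\big].
\]
Let $t=\max(|Y-z|,b_0)$. The terms with $|j-z|>2t$ sum to $O(1)$. So do the terms $c_j\cG(Y-j)$ with $|j-z|\le2t$. Since $\Lambda$ contains a square of side at least $L/3$ with a corner at $z$, there is an absolute $c_0>0$ with
\begin{equation}\label{e:barrier}
\Upsilon(j)\ge c_0\log_+(|j-z|/b_0)-C\quad(j\in\Lambda),\qquad|\Upsilon(Y)|\le C\quad(|Y-z|\le2b_0).
\end{equation}
Let $\Trap(z)$ be the event that
\begin{enumerate}[label=(T\arabic*)]
\item $|\phi_j|\le1+c_0\log_+(|j-z|/b_0)$ for all $j\in X\setminus\mathcal H$;
\item $-2\sigma_j^0\phi_j\in[M_2,M_2+1]$ for all $j\in\mathcal H$ that are not probes;
\item $|\phi_{i_l}+V^0_{i_l}-v_l|\le\frac1{100}$ for all $l$.
\end{enumerate}

\noindent\textbf{Step 2: The potential is bounded.} Assume the hypotheses of (b). Put $\tau_j=0$ at $o$ and at the probes, and $\tau_j=\sigma_j-\sigma_j^0$ elsewhere. Let $u(Y)=\sum_j\tau_j\cG(Y-j)$. Then $|u(j)-V_j|\le C$ on $\Lambda$.

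The function $\Phi=u-\Upsilon$ equals $\sum_j(\tau_j+c_j)\cG(\cdot-j)$ minus a nonnegative constant. It is subharmonic away from the spheres around the sites with $\tau_j+c_j>0$. Suppose that $\sup\Phi>0$. Then the supremum is attained on the sphere around such a site $j$. This site is occupied and differs from $o$, so $V_j\le-\phi_j$. Either $j\notin\mathcal H$, or $\sigma_j^0=-\frac12$ and $\phi_j>0$ by (T2). In both cases (T1) and \eqref{e:barrier} give $\Phi(j)\le C$.

The function $\sup\Phi-\Phi+(\tau_j+c_j)\cG(\cdot-j)$ is nonnegative and harmonic in the ball of radius $\frac34$ around $j$. It is at most $4$ at the maximizer. By Harnack's inequality it is at most $C$ at $j$, so $\sup\Phi\le C$. The same argument applies to $-u$. Hence, for an absolute constant $M_1$,
\[
|u(Y)|\le M_1\quad(|Y-z|\le2b_0),\qquad|V_j|\le M_1\quad(j\in\mathcal H).
\]

\noindent\textbf{Step 3: Soft probes.} Take $M_2\ge M_1+1$. Then (T2) and $x_j\ge0$ force $\sigma_j=\sigma_j^0$ at all sites of $\mathcal H$ other than the probes. So $u$ is harmonic for $|Y-z|<b_0-1$. For $b_0$ large, the gradient estimate for harmonic functions gives $|u(i_l)-u(z)|\le\frac1{100}$. At a probe, the other probes and $o$ contribute at most $\frac2{100}$ to $|V-V^0-u|$. Therefore
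\[
|E_{i_l}-v_l-u(z)|\le\tfrac4{100}.
\]
Choose $l$ with $v_l+u(z)\in[0.045,0.055]$. Then $0<E_{i_l}<\frac1{10}$, and we take $i^+=i_l$. The site $i^-$ is found in the same way. This proves (b) for a suitable $M$.

\medskip\noindent\textbf{Step 4: Abundance.} The probabilities of violating (T1) are summable over $\Z^2$, so $\gamma(\Trap(z))\ge2\theta$ for some $\theta=\theta(W)>0$. With probability at least $1-L^{-101}$ we have $\max_j|\phi_j|\le\log^{2/3}L$. In that case (T1) is automatic beyond an integer distance $\ell_*=L^{o(1)}$ from $z$. After dropping those conditions, the events indexed by one residue class modulo $3\ell_*$ are independent. Each class has at least $L^{\alpha/5}$ points in $Z_k$. Hoeffding's inequality and a union bound give (a).
\end{proof}

\section{Proof of the depletion theorems}\label{s:main}

We now fix the remaining constants. Take $b_0,M,\theta$ from Proposition \ref{p:trap}. Set $A=4b_0$ and $1-\zeta=e^{-\theta/16}$, and choose $\ell_0\ge10b_0$ as in Proposition \ref{p:stab}. For $D\subset X$ put
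\[
\Psi(D)=\Delta(D)+s_oU_D(o),\qquad\vartheta=-\min_{D\subset X}\Psi(D)\ge0 .
\]
These do not depend on $\phi_o$, and $\Delta(D\cup\{o\})=x_o+\Psi(D)$. Hence
\begin{equation}\label{e:gs}
\sigma\text{ is a ground state}\iff\Delta(D)\ge0\text{ for all }D\subset X,\text{ and }x_o\ge\vartheta .
\end{equation}
For a selection $\z$, let $K^*_\z=K_\z\cap\bigcap_{z\in\z}\Trap(z)$ and $\lambda(\z)=\prod_{k:\,\z\cap Z_k\ne\emptyset}\rho_k^{-2}$.

\begin{proposition}[Creating a polaron]\label{p:surgery}
There is $c_1>0$ with the following property. Let $\z$ be a selection of $t\geq1$ points with $K_\z^*\ne\emptyset$. Then there are a union $\cP$ of $t$ disjoint dipoles, whose set of occupied sites is $\z$, and a set $K'_\z\subset\R^X$ with
\begin{equation}\label{e:cost}
\gamma(K'_\z)\ge c_1^t\lambda(\z)\gamma(K_\z^*),
\end{equation}
such that on $K'_\z$:
\begin{enumerate}[label=(\roman*)]
\item $\Delta(D)\ge0$ for all $D\subset X$;
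\item $\Psi(\cP)\le-\vartheta+\e$ and $\vartheta\le L^{-\alpha/3}$;
\item every $D\subset X$ with $\Psi(D)\le-\vartheta+\e$ contains $\cP$.
\end{enumerate}
\end{proposition}

We prove the theorems first, and the proposition in Section \ref{s:surgery}.

\subsection{Proof of Theorems \ref{t:dress} and \ref{t:main}}

\begin{proof}[Proof of Theorem \ref{t:dress}]
For fixed $\sigma$, the variable $x_o$ is Gaussian with mean $s_oV_o$ and is independent of $(\phi_i)_{i\in X}$. By \eqref{e:gs},
\begin{equation}\label{e:bare}
\Pr(|E_o|\le\e\text{ in the ground state})\le\sum_\sigma\gamma(K_\emptyset)\,\Pr(0\le x_o\le\e).
\end{equation}

\noindent\textbf{Step 1: Typical configurations.} Call $\sigma$ \emph{typical} if $|V_o|\le\log L$ and
\[
\int_{K_\emptyset}\big(\Xi+\mathbf 1_{\Many^c}\big)\,d\gamma\le L^{-2}\gamma(K_\emptyset).
\]
Almost every point of $\R^X$ lies in $K_\emptyset$ for at most two configurations, one for each value of $\sigma_o$. By \eqref{e:Xi}, Proposition \ref{p:trap}(a) and the Gaussian decay of the density of $x_o$, the other configurations contribute at most $\e L^{-10}$ to \eqref{e:bare}. Fix a typical $\sigma$. Since $K_\z\subset K_\emptyset$, the polyhedron $K_\z$ is regular whenever $\gamma(K_\z)\ge L^{-2}\gamma(K_\emptyset)$.

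\medskip\noindent\textbf{Step 2: A random selection.} Let $t=\lfloor c_3m\rfloor$, with $c_3\le\theta/4$ to be chosen, and let $n=\lceil2t/\theta\rceil\le m$. Choose $n$ distinct indices $k$ uniformly, and an independent uniform point in each of the corresponding $Z_k$. Call the resulting selection $\mathbf w$, and write $\mathbf E$ for the average over these choices. Adding the points one at a time and applying Proposition \ref{p:stab}, we get
\[
\mathbf E\,\gamma(K_{\mathbf w})\ge\big(e^{-\theta n/16}-nL^{-2}\big)\gamma(K_\emptyset).
\]
Fix $\phi\in\Many$. By Chernoff's bound, the probability that $\Trap(z)$ holds for fewer than $t$ points of $\mathbf w$ is at most $e^{-\theta n/8}$. Now let $\z$ be a uniform $t$-element subset of $\mathbf w$. As $K_{\mathbf w}\subset K_\z$ and $n\le\log L$,
\[
\mathbf E\,\gamma(K^*_\z)\ge2^{-n}\big(e^{-\theta n/16}-e^{-\theta n/8}-(n+1)L^{-2}\big)\gamma(K_\emptyset)\ge c_2^t\gamma(K_\emptyset),
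\]
where $c_2>0$ depends only on $\theta$.

\medskip\noindent\textbf{Step 3: Counting.} A given selection of $t$ points is chosen with probability $\binom mt^{-1}\lambda(\z)$. By (ii) and (iii) of Proposition \ref{p:surgery}, the sets $K'_\z$ are pairwise disjoint. By \eqref{e:cost}, their union $K'$ satisfies
\[
\gamma(K')\ge\binom mt(c_1c_2)^t\gamma(K_\emptyset)\ge2^t\gamma(K_\emptyset),
\]
once we take $c_3\le c_1c_2/2$.

Suppose that $(\phi_i)_{i\in X}\in K'_\z$ and $x_o\in[\vartheta,\vartheta+\e]$. By \eqref{e:gs}, $\sigma$ is a ground state. The set $\cP\cup\{o\}$ is a polaron at $o$, with energy $x_o+\Psi(\cP)\le2\e$. Since $\vartheta\le L^{-\alpha/3}$ and $|V_o|\le\log L$, the conditional probability that $x_o\in[\vartheta,\vartheta+\e]$ is at least $\frac12\Pr(0\le x_o\le\e)$. Summing over typical $\sigma$ and comparing with \eqref{e:bare}, we find that in the ground state
\[
\Pr(|E_o|\le\e)\le2^{1-t}\,\Pr\big(\Delta(D)\le2\e\text{ for some polaron $D$ at }o\big)+\e L^{-10}.
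\]
As $t\ge c\log L$, averaging over $o$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Theorem \ref{t:dress} with $\alpha=1$, divide by $2\e$, and let $\e\downarrow0$. This gives $g_L\le2L^{-c}\widetilde g_L+L^{-10}$. Theorem \ref{t:pol} completes the proof, after decreasing $c$.
\end{proof}

\subsection{Proof of Proposition \ref{p:surgery}}\label{s:surgery}
Distinct points of $\z\cup\{o\}$ are at distance at least $L^{\alpha/5}$, and $t\le\log L$. We use these facts throughout.

\medskip\noindent\textbf{Step 1: The new environment.} Let $z\in\z\cap Z_k$. By Proposition \ref{p:trap}(b), both $\{z,z+e_1\}$ and $\{z,z-e_1\}$ are dipoles. Their potentials at $o$ have opposite signs. Let $\cP_z$ be the one with $\lambda_z:=-s_oU_{\cP_z}(o)>0$. Then $c\rho_k^{-2}\le\lambda_z\le C\rho_k^{-2}$. Put $\cP=\bigcup_z\cP_z$.

Let $Y$ be a large constant. Define $K'_\z$ as the set of $\phi'$ such that, for some $\phi\in K_\z^*$,
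\begin{gather*}
x'_j=x_j+Y\sum_{z\in\z}(1+|j-z|)^{-3}\qquad\text{for }j\in X\setminus\cP,\\
x'_a,\,x'_{a'}\ge\tfrac25,\qquad\Delta'(\cP_z)=x'_a+x'_{a'}-1\in[\lambda_z/4,\lambda_z/2]\qquad\text{for }\cP_z=\{a,a'\}.
\end{gather*}
Here $x'$ and $\Delta'$, and below $\Psi'$, are computed from $\phi'$ with the same $\sigma$.

By the bound on $|\phi_j|$ in Proposition \ref{p:trap}(b), the translation in the first line lowers the Gaussian density by a factor at most $e^{Ct}$. The second line describes a bounded planar region of area at least $\lambda_z/20$. The density is at least $c$ there, because $|V_a|,|V_{a'}|\le M$. This proves \eqref{e:cost}.

\medskip\noindent\textbf{Step 2: The main inequality.} Let $D\subset X$, and let $\cP_D$ be the union of those $\cP_z$ that are contained in $D$. We claim that for $\tau\in\{0,1\}$,
\begin{equation}\label{e:key}
\Delta'(D)+\tau s_oU_D(o)\ge\Delta'(\cP_D)+\tau s_oU_{\cP_D}(o)-\tau\e .
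\end{equation}
Put $\omega_z(G)=\sum_{j\in G}(1+|j-z|)^{-3}$. By Taylor's formula, there is a constant $Y_0=Y_0(b_0,\ell_0)$ such that
\begin{equation}\label{e:osc}
|U_G(a)-U_G(i)|\le AF_z(G)+Y_0\,\omega_z(G)\qquad\text{for all }G\subset X\text{ and sites }a,i\in z+[-b_0,b_0]^2 .
\end{equation}

The set $D_1=D\setminus\cP_D$ contains at most one site $a$ of each $\cP_z$. For such a site, let $i$ be the site with $s_i=s_a$ and $x_i\le\frac1{10}$ that Proposition \ref{p:trap}(b) provides near $z$. If $i\notin D_1$, \emph{exchange} $a$ for $i$. If $i\in D_1$, \emph{keep} $a$. Let $\widetilde D$ be the resulting set, let $D_0=D_1\cap\widetilde D$, and let $h$ be the number of exchanges.

Each exchange satisfies $x'_a-x_i\ge\frac3{10}$. Its effect on the interaction with $D_0$ is bounded by \eqref{e:osc} with $G=D_0$. So is $I(\cP_z,D_0)$ for $\cP_z\subset D$, and each $z$ is used at most once in this way. The sites involved in exchanges interact with $o$, with $\cP_D$ and with the sites of other exchanges by $o(1)h$ in total. Therefore
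\begin{equation}\label{e:exch}
\begin{aligned}
\Delta'(D_1)+I(\cP_D,D_1)+\tau s_oU_{D_1}(o)\ge{}&\Delta(\widetilde D)+\tau s_oU_{\widetilde D}(o)-A\sum_zF_z(D_0)+\frac h4\\
&+\sum_{j\in D_0}(x_j'-x_j)-Y_0\sum_z\omega_z(D_0).
\end{aligned}
\end{equation}
Since $f(\cdot-z)$ vanishes on $z+[-b_0,b_0]^2$, we have $\sum_zF_z(D_0)\le\sum_zF_z(\widetilde D)+o(1)h$. By \eqref{e:Kz}, the first line on the right of \eqref{e:exch} is then at least $-\tau\e$.

For the second line, let $\Omega=\sum_z\omega_z(D_0\setminus\cP)$ and let $h'=|D_0\cap\cP|$ be the number of kept sites. Each kept site $a$ comes with a site $i\in D_0\setminus\cP$ within distance $2b_0$ of its $z$, so $h'\le(1+2b_0)^3\Omega$. Also $x'_a-x_a\ge-3M$. The second line is thus at least $Y\Omega-(3M+2Y_0)h'$, which is nonnegative when $Y$ is large. By \eqref{e:add}, this proves \eqref{e:key}.

\medskip\noindent\textbf{Step 3: Conclusion.} Let $\lambda_*=\min_z\lambda_z\ge cL^{-\alpha/2}$. The interactions between distinct dipoles $\cP_z$ have absolute sum at most $Ct^2L^{-3\alpha/5}=o(\lambda_*)$, and also $\e=o(\lambda_*)$. Hence $\Delta'(\cP_D)\ge0$, and \eqref{e:key} with $\tau=0$ gives (i).

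Next, $\Psi'(\cP_z)\le-\lambda_z/2$. So $\Psi'(\cP_D)\ge\Psi'(\cP)+\lambda_*/3$ unless $\cP_D=\cP$. By \eqref{e:key} with $\tau=1$, every $D$ satisfies $\Psi'(D)\ge\Psi'(\cP)-\e$, and every $D\not\supset\cP$ satisfies $\Psi'(D)>\Psi'(\cP)+\e$. Finally, $-\min\Psi'\le\sum_z\lambda_z+\e\le L^{-\alpha/3}$. This proves (ii) and (iii). \qed

\end{document}
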